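# Martingale dimension versus spectral dimension: an on-diagonal bound, strict inequality, and the exact range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Murugan proved that martingale dimension is at most spectral dimension under volume doubling, a Poincaré inequality and a capacity bound. We prove the bound from on-diagonal information, with no Poincaré inequality and, in the homogeneous case, with no metric. We show that it is strict on geodesic spaces with walk dimension above two and martingale dimension at least three. Finally, we determine all possible triples of volume exponent, walk dimension and martingale dimension. This disproves a conjecture of Murugan in a family of boundary cases and proves it in all other cases.

## 1. Introduction

Let $(\mathcal E,\mathcal F)$ be a nonzero strongly local regular Dirichlet form on $L^2(X,m)$. Write $\Delta$ for its generator, $(X_t,P_x)$ for its diffusion, and $\Gamma$ for its energy measures, with $\Gamma(f,g)(X)=\mathcal E(f,g)$ and $\Gamma(f)=\Gamma(f,f)$.

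Let $\nu$ be a minimal energy-dominant measure, and let $f_1,f_2,\dots$ have dense span in $\mathcal F$. By Hino [H1, Proposition 2.10 and Theorem 3.4], the martingale dimension $d_{\rm m}$ is the $\nu$-essential supremum of
$$\operatorname{ind}(x)=\sup_N\ \operatorname{rank}\Big(\frac{d\Gamma(f_i,f_k)}{d\nu}(x)\Big)_{i,k\le N}.$$

A *heat kernel* is a symmetric, jointly measurable transition density $p_t(x,y)$ satisfying the Chapman–Kolmogorov equation everywhere outside a properly exceptional set. In statements about $p_t$, points range over the complement of that set. Constants $c,C$ may change from line to line.

### Known results

A *scale function* is an increasing homeomorphism $\Psi$ of $[0,\infty)$ such that, for some $1<\beta\le\beta'$,
$$C^{-1}(R/r)^{\beta}\le \Psi(R)/\Psi(r)\le C(R/r)^{\beta'}\qquad(0<r\le R).\tag{1.1}$$
We say that **(H)** holds if $(X,d)$ is proper, $V(x,r)=m(B(x,r))$ is doubling, and every ball $B=B(x,r)$ satisfies the following.

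- The Poincaré inequality $\int_B|u-u_B|^2dm\le C\Psi(r)\,\Gamma(u)(B(x,Cr))$ holds.
- Some $\varphi\in\mathcal F\cap C_c(B(x,2r))$ equals $1$ on $B$ and has $\mathcal E(\varphi)\le CV(x,r)/\Psi(r)$.

Let $d_{\rm s}$ be the infimum of those $D$ for which there are $C,r_0$ with
$$V(x,R)/V(x,r)\le C\big(\Psi(R)/\Psi(r)\big)^{D/2}\qquad(x\in X,\ 0<r\le R\le r_0).\tag{1.2}$$
This is the spectral dimension of [CM], by their Lemma 4.3.

Hino [H2] proved $d_{\rm m}\le d_{\rm s}$ for certain self-similar fractals and conjectured it in general. Murugan [M3] treated Gaussian heat kernel bounds. Eriksson-Bique and Murugan [EM1] proved $d_{\rm m}<\infty$ under sub-Gaussian bounds, and Hino [H3] gave a general criterion for $d_{\rm m}=1$. The best previous bound is that of Chen and Murugan [CM]: **under (H), $1\le d_{\rm m}\le d_{\rm s}$.**

Call $(\alpha,\beta,n)$ *realizable* if some proper geodesic space with $V(x,r)\asymp r^\alpha$ for $r<\operatorname{diam}X$ carries a diffusion with $d_{\rm m}=n$ whose heat kernel has upper and lower bounds of the form
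$$\frac{C}{V(x,t^{1/\beta})}\exp\Big(-c\big(d(x,y)^\beta/t\big)^{1/(\beta-1)}\Big).$$
On such spaces these bounds are equivalent to (H) with $\Psi(r)=r^\beta$, by [EB, Theorem 1.1] and the usual chaining argument. The bounds also force the metric to be bi-Lipschitz to a geodesic one [M1, Theorem 2.11; KM, Proposition A.1], so "geodesic" is no restriction.

Murugan [M2, Conjecture 5.18] conjectured that $(\alpha,\beta,n)$ is realizable whenever $2\le\beta\le\alpha+1$ and $1\le n\le2\alpha/\beta$; see also [EM2, Section 2]. The first condition is necessary, and it is sufficient when $n=1$ [M2]. Products of those examples reach $n\le\alpha/(\beta-1)$.

### New results

**Theorem A.** *Suppose that a heat kernel exists.*

*(i) If $0<\sup_xp_t(x,x)\le C\inf_xp_t(x,x)<\infty$ for all small $t$, then*
$$d_{\rm m}\le\max\Big\{1,\ \liminf_{t\downarrow0}\frac{2\log p_t(x,x)}{\log(1/t)}\Big\}.$$

*(ii) Let $m$ be doubling and $\Psi$ a scale function. Suppose that for all $x,y$ and all small $t$,*
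$$p_t(x,y)\le \frac{C}{V(x,\Psi^{-1}(t))},\qquad P_x\big(X_t\in B(x,C\Psi^{-1}(t))\big)\ge c.$$
*Then $d_{\rm m}\le\max\{1,d_{\rm s}\}$.*

Condition (H) implies the hypotheses of (ii), and it implies $d_{\rm s}\ge1$ [CM, Lemma 4.2]. So (ii) contains the bound of [CM]. Part (i) has no geometric hypothesis, and its lower limit can be smaller than $d_{\rm s}$ even under (H). Example 3.2 shows that an upper bound on $p_t$ alone is not enough.

**Theorem B.** *Assume (H), that $X$ is geodesic, and that $\beta>2$ in (1.1). There is $\gamma>0$, depending only on the constants in (H) and (1.1), such that if $d_{\rm m}\ge3$ then*
$$d_{\rm m}\le d_{\rm s}-\gamma\,(d_{\rm m}-2)<d_{\rm s}.$$

**Theorem C.** *Let $n\ge1$ be an integer. The triple $(\alpha,\beta,n)$ is realizable if and only if $2\le\beta\le\alpha+1$ and one of the following holds:*

1. *$n<2\alpha/\beta$;*
2. *$n=2\alpha/\beta$, and either $n\le2$ or $\beta=2$.*

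Thus Murugan's conjecture fails exactly when $\beta>2$ and $n=2\alpha/\beta\ge3$, for instance at $(6,4,3)$.

Pushing measures to $\mathbb R^n$ and testing on small balls is Hino's idea [H2], and we use resolvent coordinates as in [CM]. The main new step is to blow up the path of the diffusion.

## 2. Two lemmas valid for every strongly local form

Choose $g_i\in C_c(X)$ with dense span in $L^2$, and put $f_i=(1-\Delta)^{-1}g_i$, taken quasi-continuous. The $f_i$ have dense span in $\mathcal F$, and each $f_i$ and $\Delta f_i$ is bounded. After rescaling the $g_i$, the measure $\nu=2\sum_i\Gamma(f_i)$ is finite. It is minimal energy-dominant and charges no set of zero capacity. Let $L$ be the positive continuous additive functional with Revuz measure $\nu$. It is finite at finite times, almost surely for quasi-every starting point.

Let $f=(f^1,\dots,f^n)$ be an $n$-tuple of the $f_i$, and put
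$$A=\big(2\,d\Gamma(f^i,f^k)/d\nu\big)_{i,k\le n}.$$
This matrix is bounded. For $\nu$-a.e. $y$ with $\operatorname{ind}(y)\ge n$, one of the countably many such tuples has $A(y)$ invertible.

We use two standard facts. Functions vanish at the cemetery.

- By Fukushima's decomposition and strong locality [FOT, Chapter 5], $M_t=f(X_t)-f(X_0)-\int_0^t\Delta f(X_s)\,ds$ is a continuous martingale with bracket $\int_0^tA(X_s)\,dL_s$.
- Put $\tau_u=\inf\{t:L_t>u\}$. For $\lambda>0$, the operators $Q^\lambda_ug(x)=E_x[e^{-\lambda\tau_u}g(X_{\tau_u})]$ form a strongly continuous symmetric contraction semigroup on $L^2(\nu)$. This is [FOT, Theorem 6.2.1] for the diffusion killed at rate $\lambda$.

**Lemma 2.1.** *For $\nu$-a.e. $y$ with $A(y)$ invertible, the following holds. Put*
$$H^\ell=\ell^{-1}A(y)^{-1/2}(f-f(y)).$$
*Under $P_y$ there are continuous processes $W^\ell$ that converge in law, as $\ell\downarrow0$, to a standard Brownian motion $W$ in $\mathbb R^n$. Moreover, for every $K<\infty$,*
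$$\sup\big\{|H^\ell(X_t)-W^\ell(L_t/\ell^2)|:\ L_t\le K\ell^2\big\}\to0\quad\text{a.s.}\tag{2.1}$$

*Proof.* Let $G$ be the event that, as $u\downarrow0$,
$$\tau_u=O(u)\qquad\text{and}\qquad \frac1u\int_0^uA(X_{\tau_v})\,dv\to A(X_0).$$
Along a path, almost every $s<L_\infty$ is a point of differentiability of the monotone function $\tau$ and a Lebesgue point of $v\mapsto A(X_{\tau_v})$. For such $s$, the path shifted by $\tau_s$ lies in $G$.

Put $q(x)=P_x(G^c)$. The strong Markov property and Fubini's theorem give $\int_0^\infty Q^1_sq\,ds=0$. By strong continuity, $q=0$ $\nu$-a.e.

Fix $y$ with $q(y)=0$. The martingale $M$ is constant on intervals where $L$ is constant. Hence $N_u=M_{\tau_u}$ is a continuous martingale with bracket $\int_0^{u\wedge L_\infty}A(X_{\tau_v})\,dv$, and $M_t=N_{L_t}$ [RY, Chapter V, §1].

Set $W^\ell(u)=\ell^{-1}A(y)^{-1/2}N_{\ell^2u}$. On $G$, its bracket at time $u$ tends to $uI$. The martingale central limit theorem [EK, Theorem 7.1.4] gives the convergence in law. The supremum in (2.1) is at most $C\ell^{-1}\tau_{K\ell^2}=O(\ell)$. ∎

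The next lemma says that the clock $L$ has a well-defined order of magnitude.

**Lemma 2.2.** *Let $t_j\to0$, and let $T_j$ be an exponential time of mean $t_j$, independent of the diffusion. For $\nu$-a.e. $y$ there are a subsequence and numbers $\ell_j\to0$ along which $L_{T_j}/\ell_j^2$ is tight in $(0,\infty)$ under $P_y$.*

*Proof.* Let $\xi=L_{T_j}$ and $Q=Q^{1/t_j}$. Then $P_y(\xi>u)=P_y(\tau_u<T_j)=Q_u1(y)$. By symmetry and the spectral theorem,
$$\int P_y(\xi>u)P_y(\xi>v)\,d\nu(y)=\langle Q_{u+v}1,1\rangle_{\nu}=\int e^{-a(u+v)}\pi(da).$$
Here $\pi$ has mass $\nu(X)$, and $\pi(\{0\})=0$ because $\xi<\infty$.

Let $\xi'$ be an independent copy of $\xi$ under $P_y$. The identity shows that, after integration in $y$, the law of $(\xi,\xi')$ is a mixture of laws of i.i.d. exponential pairs. The ratio of such a pair has a law independent of the rate. Therefore $J_j(y)=E_y|\log(\xi/\xi')|$ satisfies $\int J_j\,d\nu=C\nu(X)$, with $C$ absolute.

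By Fatou's lemma, for $\nu$-a.e. $y$ the numbers $J_j(y)$ are bounded along a subsequence. By Fubini's theorem there is $\ell_j>0$ with $E_y|\log(L_{T_j}/\ell_j^2)|\le J_j(y)$. This gives tightness. Since $L_{T_j}\to0$ in probability, $\ell_j\to0$. ∎

## 3. Proof of Theorem A

Both parts follow from a pointwise criterion.

**Proposition 3.1.** *Suppose that a heat kernel exists, and fix $t_j\to0$. For $\nu$-a.e. $y$ the following holds. Suppose there are $D>0$, $C<\infty$ and Borel sets $\Omega_j$ of finite positive measure such that*
$$\liminf_j\frac1{t_j}\int_0^{t_j}P_y(X_s\in\Omega_j)\,ds>0\tag{3.1}$$
*and, for every $\lambda\in(0,1)$,*
$$\limsup_j\ m(\Omega_j)\sup_{z}\sup_{z'\in\Omega_j}p_{\lambda t_j}(z,z')\le C\lambda^{-D/2}.\tag{3.2}$$
*Then $\operatorname{ind}(y)\le\max\{1,D\}$.*

*Proof.* Let $2\le n\le\operatorname{ind}(y)$. Discarding a null set of $y$, we may assume that Lemmas 2.1 and 2.2 hold at $y$ for some $n$-tuple $f$. We show that $n\le D$, passing to subsequences freely. Write $H_j=H^{\ell_j}$, $W^j=W^{\ell_j}$ and $Z_j=H_j(X_{T_j})$.

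**Step 1: limit measures.** The pairs $(W^j,L_{T_j}/\ell_j^2)$ converge in law to a pair $(W,\xi)$ with $0<\xi<\infty$. By (2.1), the law $\sigma_j$ of $Z_j$ converges to the law $\sigma$ of $W(\xi)$. Brownian motion in dimension $n\ge2$ does not hit a given point at positive times, so $\sigma$ has no atoms.

By (3.1) and tightness, we can fix $K$ so that the measures
$$\sigma_j'=P_y\big(Z_j\in\cdot\,,\ X_{T_j}\in\Omega_j,\ L_{T_j}\le K\ell_j^2\big)$$
have masses bounded below. They converge weakly to a measure $\sigma'$ with $0\ne\sigma'\le\sigma$.

The probability measures $\mu_j=(H_j)_*(m|_{\Omega_j})/m(\Omega_j)$ converge vaguely to a finite measure $\mu$. Put $\omega=\mu+\sigma$.

**Step 2: the key inequality.** We claim that for $a\ne0$, $0<r<\min\{1,|a|/4\}$ and $0<\lambda<1$,
$$\sigma'(B(a,r))\le C\lambda^{-D/2}\,\omega(B(a,3r))^2+C_a\,\lambda\, r^{n-2}.\tag{3.3}$$
Write $T=T_j$, $s=\lambda t_j$ and $S=\Omega_j\cap H_j^{-1}(B(a,r))$. We split the event $\{X_T\in S,\ L_T\le K\ell_j^2\}$ into two parts.

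The first part is where $T>s$ and $H_j(X_{T-s})\in B(a,2r)$. By lack of memory and the Markov property, its probability is at most
$$\sigma_j(B(a,2r))\ \sup_zP_z(X_s\in S).$$
Since $m(S)=m(\Omega_j)\mu_j(B(a,r))$, condition (3.2) bounds the upper limit by the first term in (3.3).

On the second part, $H_j(X)$ is outside $B(a,2r)$ at time $(T-s)^+$ and inside $B(a,r)$ at time $T$. Let $\theta_1<\theta_2<\cdots$ be the successive entrance times of $H_j(X)$ into $\overline B(a,r)$, separated by exits from $B(a,2r)$. Then $T\in[\theta_k,\theta_k+s]$ for some $k$ with $L_{\theta_k}\le K\ell_j^2$.

Let $N_j$ count the finite $\theta_k$ with $L_{\theta_k}\le K\ell_j^2$. The time $T$ is independent of the diffusion and has density at most $1/t_j$. So the second part has probability at most $E_y\min\{1,\lambda N_j\}$.

For a continuous path $w$, let $\mathcal N(w)$ count its entrances into $\overline B(a,4r/3)$ during $[0,K]$, separated by exits from $B(a,5r/3)$. This functional is upper semicontinuous. When the error in (2.1) is at most $r/3$, we have $N_j\le\mathcal N(W^j)$. Hence
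$$\limsup_jE_y\min\{1,\lambda N_j\}\le\lambda\, E\mathcal N(W).$$

After each entrance, $W$ stays in $B(a,5r/3)$ for time $r^2$ with conditional probability at least $c$. The density of $W(u)$ on $B(a,2r)$ is bounded by a constant depending only on $a$ and $n$. So the expected time spent there before $K+1$ is at most $C_ar^n$. Thus $E\mathcal N(W)\le C_ar^{n-2}$, which proves (3.3).

**Step 3: a density point.** Since $\sigma'$ has no atoms and $\sigma'\le\omega$, differentiation of measures in $\mathbb R^n$ shows that $\sigma'$-a.e. $a$ satisfies
$$a\ne0,\quad\omega(\{a\})=0,\quad\lim_{r\to0}\frac{\sigma'(B(a,r))}{\omega(B(a,r))}>0,\quad\liminf_{r\to0}\frac{\omega(B(a,r))}{r^n}>0.$$
Fix such an $a$. The last property gives radii $r\to0$ with $\omega(B(a,3r))\le4^n\omega(B(a,r))$. Along these radii, $v=\omega(B(a,r))$ tends to $0$, and (3.3) gives
$$v\le C_1\big(\lambda^{-D/2}v^2+\lambda r^{n-2}\big).$$
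Taking $\lambda=(2C_1v)^{2/D}$ yields
$$v^{1-2/D}\le Cr^{n-2}.$$
If $D<2$, the left side tends to infinity, which is impossible. So $D\ge2$. Then $v\ge cr^n$ forces $n(1-2/D)\ge n-2$, that is, $n\le D$. ∎

*Proof of Theorem A(ii).* Take $D>d_{\rm s}$, any $t_j\to0$, and $\Omega_j=B(y,C\Psi^{-1}(t_j))$. The second hypothesis gives (3.1). For $z'\in\Omega_j$, symmetry, doubling and (1.2) give
$$m(\Omega_j)\,p_{\lambda t_j}(z,z')\le C\frac{V(z',\Psi^{-1}(t_j))}{V(z',\Psi^{-1}(\lambda t_j))}\le C\lambda^{-D/2}.$$
Apply Proposition 3.1 and let $D\downarrow d_{\rm s}$. ∎

*Proof of Theorem A(i).* Let $\phi(t)=\sup_xp_t(x,x)=\sup_{x,y}p_t(x,y)$. This function is nonincreasing. Let $D$ exceed the lower limit in the statement. The numbers $a_k=2^{-kD/2}\phi(2^{-k})$ then satisfy $\liminf a_k=0$ and $a_{k+1}\ge2^{-D/2}a_k$.

For each $j$ there are arbitrarily large $k$ with $a_{k+i}\le a_k$ for all $1\le i\le j$. Otherwise $a_k$ would increase along a sequence with gaps at most $j$, and so would be bounded below by a positive constant.

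Choose such a $k\ge j$, and put $t_j=2^{-k-1}$ and $\phi_j=\phi(2t_j)$. For each fixed $\lambda\in(0,1)$ and all large $j$,
$$\phi(\lambda t_j)\le(4/\lambda)^{D/2}\phi_j.\tag{3.4}$$

Given $y$, let $g=\frac2{t_j}\int_{t_j/2}^{t_j}p_s(y,\cdot)\,ds$. Then $\int g\,dm\le1$ and $g\le8^{D/2}\phi_j$. By Chapman–Kolmogorov and the hypothesis, $\int g^2dm\ge\phi_j/C$.

Put $\Omega_j=\{g\ge\phi_j/(2C)\}$. Then $m(\Omega_j)\le2C/\phi_j$, so (3.4) gives (3.2). Also $\int_{\Omega_j}g^2dm\ge\phi_j/(2C)$, so $\int_{\Omega_j}g\,dm\ge c$. This gives (3.1), and Proposition 3.1 applies. ∎

**Example 3.2.** *For every $n$ there is a strongly local regular form with $d_{\rm m}=n$ such that $\sup_{x,y}p_t(x,y)\le C_Dt^{-D/2}$ for all $t\le1$ and all $D>2$.*

Let $X=[0,1]^n$. Let $F$ range over the slices obtained by fixing between $0$ and $n-1$ coordinates at rational values. Choose summable weights $c_F>0$ and put
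$$\mathcal E(u)=\sum_Fc_F\int_F|\nabla_Fu|^2\qquad(u\in C^1(X)).$$
Enumerate the rational points as $x_1,x_2,\dots$. Any two are joined by finitely many one-dimensional slices, so $u(x_i)^2\le C_i(\mathcal E(u)+u(x_1)^2)$. Let $m=\sum_i2^{-i}e^{-C_i}\delta_{x_i}$.

Suppose $u_k$ is $\mathcal E$-Cauchy and tends to $0$ in $L^2(m)$. By induction on $\dim F$, it converges in $H^1(F)$ to a function with zero trace on a dense family of parallel hyperplanes, hence to $0$. So the form is closable.

The closure is regular and strongly local, and the term $F=X$ gives $d_{\rm m}=n$. The choice of $m$ gives $\|u\|_{L^q(m)}^2\le C_q(\mathcal E(u)+\|u\|_2^2)$ for every $q<\infty$. With $q=2D/(D-2)$, this Sobolev inequality implies the stated heat kernel bound [Va].

## 4. Proof of Theorem B

We use three consequences of (H), at small radii. Let $f$ be a tuple of linear combinations of the $f_i$, and put $\Gamma_f=\sum_i\Gamma(f^i)$ and $G^2=\sum_i\|\Delta f^i\|_\infty^2$.

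**(F1)** The diffusion can be started at every point, and $p_t(x,y)\le C/V(x,\Psi^{-1}(t))$. There are $K_1,K$ such that, with $t=\Psi(K_1R)$, the kernel killed outside $B(y,KR)$ satisfies
$$p^{B(y,KR)}_u(y,z)\ge c/V(y,R)\qquad(z\in B(y,2R),\ t\le u\le2t).$$
See [EB, Theorem 3.3], [GHL, Theorem 1.2] and [BGK, Theorem 3.1].

**(F2)** The map $f$ is continuous. There are $\Lambda\ge1$ and $\theta>0$ such that, for $z,z'\in B(x,r)$,
$$|f(z)-f(z')|^2\le C\Big(\frac{d(z,z')}r\Big)^{2\theta}\Psi(r)\Big(\frac{\Gamma_f(B(x,\Lambda r))}{V(x,r)}+\Psi(r)G^2\Big).$$
This is [CM, Lemma 2.4] applied to $f-f_{B(x,4r)}$, followed by the Poincaré inequality. We enlarge $K$ so that $K\ge4\Lambda$.

**(F3)** The Caccioppoli inequality holds:
$$\frac{\Gamma_f(B(x,r))}{V(x,r)}\le C\Big(\frac{(\operatorname{osc}_{B(x,2r)}f)^2}{\Psi(r)}+\Psi(r)G^2\Big).$$
It follows by testing $\Delta f$ against $\varphi^2(f-f(x))$, where $\varphi$ is the cutoff in (H), truncated to $[0,1]$.

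The next lemma is a quantitative form of Kajino and Murugan's argument for singularity of energy measures [KM].

**Lemma 4.1.** *Under the hypotheses of Theorem B there are $\varepsilon,\kappa\in(0,1)$ and $c,C$, depending only on the constants in (H) and (1.1), with the following property. For every $i\ge1$, every small ball $B(x,\varrho)$ contains a ball $B(z,r)$ with $c\varepsilon^i\varrho\le r\le\varepsilon^i\varrho$ and*
$$(\operatorname{osc}_{B(z,r)}f)^2\le C\Psi(r)\Big((1-\kappa)^i\frac{\Gamma_f(B(x,\varrho))}{V(x,\varrho)}+\Psi(\varrho)G^2\Big).$$

*Proof.* By [HK, Theorem 2.2], $X$ has nested Borel partitions into cubes such that a cube $Q$ of generation $k$ satisfies
$$B(z_Q,c_0\delta^k)\subset Q\subset B(z_Q,C_0\delta^k).$$
Put $a(Q)=\Gamma_f(Q)/m(Q)$ and $e=\Psi(\varrho)G^2$. Let $l$ be a large integer, fixed below, and let $\varepsilon=\delta^l$. By a *descendant* of $Q$ we mean a subcube $l$ generations later. By doubling there is $\kappa=\kappa(l)\in(0,1/2]$ such that $m(Q')\ge\kappa m(Q)$ for all descendants $Q'$.

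We claim that every cube $Q$ of size $s=\delta^k\le\varrho$ has a descendant with
$$a(Q')\le\max\{(1-\kappa)a(Q),\,Ce\}.\tag{4.1}$$
Suppose all descendants satisfy $a(Q')>(1-\kappa)a(Q)$. Subtracting the contributions of the other descendants gives, for each $Q'$,
$$\Gamma_f(Q')\le a(Q)\big(m(Q')+\kappa m(Q)\big)\le2a(Q)m(Q').$$

In the rest of the proof of the claim, constants do not depend on $l$. For $x'\in B(z_Q,c_0s/2)$, the ball $B(x',\Lambda\varepsilon s)$ is covered by descendants lying in $B(x',C\varepsilon s)$. So (F2) gives
$$(\operatorname{osc}_{B(x',\varepsilon s)}f)^2\le C\Psi(\varepsilon s)(a(Q)+e).$$
Sum these oscillations along geodesics from $z_Q$, using at most $C/\varepsilon$ balls. By (1.1),
$$(\operatorname{osc}_{B(z_Q,c_0s/2)}f)^2\le C\varepsilon^{\beta-2}\Psi(s)(a(Q)+e).$$
Then (F3) gives
$$\Gamma_f(B(z_Q,c_0s/4))\le C\big(\varepsilon^{\beta-2}a(Q)+e\big)m(Q).$$

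The descendants meeting $B(z_Q,c_0s/8)$ lie in this ball and have $a(Q')\ge a(Q)/2$. So the left side is at least $c\,a(Q)m(Q)$. Since $\beta>2$, we can fix $l$ so large that these two bounds give $a(Q)\le Ce$. Some descendant has $a(Q')\le a(Q)$, and (4.1) follows.

Now start from a cube $Q_0\subset B(x,\varrho)$ of size $s\le\varrho$ comparable to $\varrho$. Applying (4.1) $i$ times gives a cube $Q_i$ with $a(Q_i)\le\max\{(1-\kappa)^ia(Q_0),Ce\}$. Apply (F2) with centre $z_{Q_i}$ and radius $r=c_0\varepsilon^is/\Lambda$. ∎

*Proof of Theorem B.* Let $n=d_{\rm m}\ge3$ and $D>d_{\rm s}$. By Theorem A, $D>n$. We compare two estimates for the probability of hitting a ball supplied by Lemma 4.1.

**Step 1: choice of scales.** The $5r$-covering lemma and doubling show that
$$\liminf_{r\to0}\Gamma_f(B(y,r))/V(y,r)>0\qquad\text{for }\Gamma_f\text{-a.e. }y.$$
So we can choose an $n$-tuple $f$ and a point $y$ where both this and Lemma 2.1 hold. Replace $f$ by $A(y)^{-1/2}f$. From now on constants may depend on $f,y,D$, but not on $i$ or $j$.

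Let $h(R)=\sup_{B(y,R)}|f-f(y)|$. By (F3), $h(R)^2\ge c\Psi(R)\ge cR^{\beta'}$ for small $R$. This polynomial lower bound gives radii $R_j\to0$ with $h(KR_j)\le Ch(R_j)$.

Put $\ell_j=h(KR_j)$ and $H_j=(f-f(y))/\ell_j$. Then $\ell_j\to0$, and $|H_j|\le1$ on $B(y,KR_j)$. The lower bound on $h$ and (F3) give
$$\Psi(R_j)G^2=o\Big(\frac{\ell_j^2}{\Psi(R_j)}\Big),\qquad\frac{\Gamma_f(B(y,KR_j/2))}{V(y,R_j)}\le C\frac{\ell_j^2}{\Psi(R_j)}.\tag{4.2}$$
By (F2), $|H_j(z)-H_j(z')|\le C(d(z,z')/R_j)^\theta$ on $B(y,2R_j)$. Also $\sup_{B(y,R_j)}|H_j|\ge c$. Hence $B(y,2R_j)$ contains a ball of radius $c_1R_j$ on which $|H_j|\ge c_2$.

Fix $i$ and apply Lemma 4.1 in that ball. We obtain balls $B_j=B(z_j,r_j)$. With $\psi_j=\Psi(r_j)/\Psi(R_j)$, (4.2) gives
$$(\operatorname{osc}_{B_j}H_j)^2\le C(1-\kappa)^i\psi_j\qquad\text{for large }j.$$
Along a subsequence, $\psi_j\to\psi\in[c\varepsilon^{i\beta'},C\varepsilon^{i\beta}]$ and $H_j(z_j)\to a$, where $|a|\ge c_2$. Thus, for large $j$,
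$$H_j(B_j)\subset B(a,\rho),\qquad\text{where }\rho^2=C(1-\kappa)^i\psi.$$
Let $q_j$ be the $P_y$-probability of hitting $B_j$ before leaving $B(y,KR_j)$.

**Step 2: upper bound.** Fix $U<\infty$. On the hitting event, apart from an event of probability $o(1)$, (2.1) gives one of two alternatives. Either $W^{\ell_j}$ hits $\overline B(a,2\rho)$ by time $U$, or $|W^{\ell_j}|\le2$ on all of $[0,U]$. Both conditions are closed. Letting $j\to\infty$ and then $U\to\infty$ gives
$$\limsup_jq_j\le P\big(W\text{ hits }\overline B(a,2\rho)\big)\le(2\rho/c_2)^{n-2}.$$

**Step 3: lower bound.** Put $t=\Psi(K_1R_j)$ and $v=m(B_j)/V(y,R_j)$. By (F1), the expected time spent in $B_j$ before time $2t$ and before leaving $B(y,KR_j)$ is at least $ctv$.

By the strong Markov property, the upper bound in (F1), and (1.2), the same expectation is at most
$$q_j\int_0^{2t}\min\{1,\,C(t/u)^{D/2}v\}\,du\le Cq_j\,t\,v^{2/D}.$$
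Also $v\ge c\psi_j^{D/2}$ by (1.2). Therefore $q_j\ge cv^{1-2/D}\ge c\psi_j^{(D-2)/2}$.

**Step 4: comparison.** Define $\gamma>0$ by $\varepsilon^{\beta'\gamma}=1-\kappa$, so that $(1-\kappa)^i\le C\psi^\gamma$. Steps 2 and 3 give
$$\psi^{D-2}\le C\psi^{(1+\gamma)(n-2)}.$$
As $i\to\infty$ we have $\psi\to0$. Hence $D-2\ge(1+\gamma)(n-2)$. Let $D\downarrow d_{\rm s}$. ∎

## 5. Proof of Theorem C

For a realizable triple, $d_{\rm s}=2\alpha/\beta$. Necessity follows from Theorems A and B and the known condition $2\le\beta\le\alpha+1$. Sufficiency for $n=1$ is in [M2]. It remains to construct examples with $n\ge2$.

We use Laakso's identifications [La] with non-uniform weights, as in [Sc]. We then change the reference measure and the metric, in the spirit of [Ki] and [BM]. One distinguished sheet at each level supplies the geodesics, while the other sheets are tuned to give the required exponents.

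### 5.1 A general construction

Fix an integer $b\ge2$ and finite sets $S_k\ni0$ for $k\ge1$. Give $S_k$ a probability vector $\pi_k$, with all entries bounded below uniformly in $k$. Put
$$\widehat X=[0,1]^n\times\prod_kS_k,\qquad\mu=\mathrm{Leb}\otimes\bigotimes_k\pi_k.$$
A number in $(0,1)$ has *level* $k$ if it lies in $b^{-k}\mathbb Z\setminus b^{1-k}\mathbb Z$. Identify $(x,w)$ with $(x,w')$ when $x_1$ has level $k$ and $w,w'$ differ only in the $k$-th digit. This equivalence relation is closed. Let $X$ be the quotient.

A *$k$-cell* is the image in $X$ of $I\times\{w:w_1\cdots w_k=a\}$, where $I$ is a closed $b$-adic cube of side $b^{-k}$. We call $I$ its cube and $a$ its address. A $k$-cell $Q$ meets boundedly many $k$-cells; let $N(Q)$ be their union.

Let $m$ be a probability measure on $\widehat X$ that charges no set $\{x_i=\text{const}\}$. We regard $m$ and $\mu$ as measures on $X$. Suppose the cells have weights $r(Q)$, with $r(X)=1$, satisfying the following.

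- **(W1)** If $Q'$ is a child of $Q$, then $1/b\le r(Q')/r(Q)\le\vartheta$, for a fixed $\vartheta<1$. The ratio equals $1/b$ if the new digit is $0$ and the cube of $Q'$ touches the boundary of the cube of $Q$.
- **(W2)** If two $k$-cells $Q,Q'$ meet, then $r(Q')\le C_0r(Q)$.
- **(W3)** Every $k$-cell satisfies $m(Q)\asymp r(Q)^\alpha$ and $b^{2k}\mu(Q)\asymp r(Q)^{\alpha-\beta}$.

**Proposition 5.1.** *If $n\ge2$, $\beta\ge2$ and (W1)–(W3) hold, then $(\alpha,\beta,n)$ is realizable.*

*Proof.* **Step 1: the metric.** A *chain* is a finite sequence of cells $R_i$, of arbitrary levels $k_i$, in which consecutive cells meet. Let $d(p,q)$ be the infimum of $\sum r(R_i)$ over chains from $p$ to $q$.

First observe that *if a chain has $\sum b^{-k_i}<b^{-k}$, then all $k$-cells meeting it have a common point.* Indeed, its projection to the $l$-th axis is an interval containing at most one point of $b^{-k}\mathbb Z$. Let $v_l$ be that point, or any point of the interval if there is none. The cubes of all the $k$-cells in question contain $v=(v_l)$. Along the chain, the first $k$ digits can change only at $x_1=v_1$, and only in the digit given by the level of $v_1$. So these cells share a point over $v$.

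We next show that, for $k$-cells $Q\ni p$ and $Q'\ni q$,
$$d(p,q)<r(Q)/C_0\quad\Longrightarrow\quad Q\cap Q'\ne\emptyset.\tag{5.1}$$
Take a chain from $p$ to $q$ with $\sum r(R_i)<r(Q)/C_0$. We prove by induction that $b^{k-k_i}\le C_0r(R_i)/r(Q)$.

Choose a $k$-cell $R$ that is an ancestor or a descendant of $R_i$ (or $R_i$ itself) and meets $R_{i-1}$. For $i=1$, choose it to contain $p$. The induction hypothesis and the observation show that $R$ meets $Q$, so $r(R)\ge r(Q)/C_0$. This excludes $k_i\le k$. Then (W1) gives $r(R_i)\ge b^{k-k_i}r(R)$, completing the induction. The observation now applies to the whole chain and proves (5.1).

If $d(p,q)=0$, then (5.1) holds for every $k$. Since the relation is closed, $p=q$. So $d$ is a metric. The map $\widehat X\to(X,d)$ is continuous, so $X$ is compact and $d$ induces the quotient topology. For $p\in Q$ we have
$$B(p,r(Q)/C_0)\subset N(Q)\subset B(p,Cr(Q)).\tag{5.2}$$
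With (W1)–(W3), this gives $m(B(p,\varrho))\asymp\varrho^\alpha$ for $\varrho\le1$.

**Step 2: geodesics.** For a cell $Q$ with address $a$, let $Z(Q)$ be the union of the edges of its cube, placed in the sheet $a000\cdots$. Cover a segment of such an edge by small subcells of $Q$ in that sheet. The equality case of (W1) shows that each edge has $d$-length at most $r(Q)$.

The union of the sets $Z(Q')$ over the children $Q'$ of a $k$-cell $Q$ contains $Z(Q)$. It is connected: each value of the new digit gives a connected grid, and these grids meet where $x_1$ has level $k+1$. Its total length is at most $Cr(Q)$.

Follow nested cells shrinking to a point of $Q$ and sum the geometric series given by (W1). This joins the point to $Z(Q)$ by a path of length at most $Cr(Q)$. By the definition of $d$, any $p,q$ are therefore joined by a path of length at most $Cd(p,q)$.

Replace $d$ by the induced length metric. It is bi-Lipschitz to $d$, it is geodesic by compactness, and (5.2) still holds.

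**Step 3: Poincaré inequalities.** Let $\mathcal C$ be the algebra of functions on $X$ whose lifts depend on finitely many digits and are Lipschitz in $x$. For $u\in\mathcal C$ put
$$\Gamma(u)=|\nabla_xu|^2\mu,\qquad\mathcal E(u)=\Gamma(u)(X).$$
Let $u_Q$ be the $\mu$-mean of $u$ on a $k$-cell $Q$.

For $j\ge k$, let $u_j$ be the average of $u$ over the digits after the $j$-th. For $j>k$, the difference $u_j-u_{j-1}$ vanishes where $x_1$ has level $j$. Every segment crossing the cube of $Q$ in the $x_1$-direction contains such a point.

Apply the one-dimensional Poincaré inequality to these differences, and the Poincaré inequality of the cube to $u_k-u_Q$. These functions sum to $u-u_Q$. They are mutually orthogonal in $L^2(Q,\mu)$, and so are their gradients. Hence
$$\int_Q|u-u_Q|^2d\mu\le b^{-2k}\,\Gamma(u)(Q).\tag{5.3}$$
By (W3), every child $Q'$ of $Q$ satisfies $|u_{Q'}-u_Q|^2\le Cr(Q)^{\beta-\alpha}\Gamma(u)(Q)$.

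Let $v_j$ equal $u_R$ on each $j$-cell $R\subset Q$. Then $v_j\to u$ in $L^2(Q,m)$, and
$$\|v_{j+1}-v_j\|_{L^2(Q,m)}^2\le C\sum_Rr(R)^\beta\Gamma(u)(R)\le C\vartheta^{(j-k)\beta}r(Q)^\beta\Gamma(u)(Q).$$
Summing the norms gives
$$\int_Q|u-u_Q|^2dm\le Cr(Q)^\beta\,\Gamma(u)(Q).\tag{5.4}$$

Call two $k$-cells with addresses $a,a'$ *adjacent* if their cubes have a common $(n-1)$-face on which $(x,aw)$ and $(x,a'w)$ coincide in $X$ for every tail $w$. The mean of $u$ over that face is the same for both cells. By integration in the normal direction, its squared distance from $u_Q$ is at most
$$b^{-2k}\Gamma(u)(Q)/\mu(Q)\le Cr(Q)^{\beta-\alpha}\Gamma(u)(Q).$$

Two $k$-cells with a common point are linked by at most $n+1$ adjacencies through cells containing that point: change the cube one coordinate at a time, and then change the address. With (5.4) and (W2), this gives
$$\int_{N(Q)}|u-u_Q|^2dm\le Cr(Q)^\beta\,\Gamma(u)(N(Q)).$$
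By (5.2), the Poincaré inequality in (H) holds on $\mathcal C$ with $\Psi(r)=r^\beta$.

**Step 4: cutoffs.** The *vertices* of a cell with address $a$ are the points $(v,a000\cdots)$, where $v$ is a vertex of its cube. Given a $k$-cell $Q$, let $\varphi_Q$ equal $1$ at its vertices and $0$ at all other vertices of $k$-cells. Extend it multilinearly in $x$ on each $k$-cell.

Identified faces have identified vertices, so $\varphi_Q\in\mathcal C$. It equals $1$ on $Q$ and vanishes outside $N(Q)$. Since $|\nabla\varphi_Q|\le Cb^k$, we have $\mathcal E(\varphi_Q)\le Cr(Q)^{\alpha-\beta}$.

Given a ball $B(p,\varrho)$ with $\varrho\le\operatorname{diam}X$, take the maximal cells with $r(Q)\le\eta\varrho$ that meet it, where $\eta$ is a small constant. They overlap in null sets and have measure comparable to $\varrho^\alpha$, so their number is bounded. The maximum of their functions $\varphi_Q$ equals $1$ on $B(p,\varrho)$, is supported in $B(p,2\varrho)$, and has energy at most $C\varrho^{\alpha-\beta}$. For larger balls use the constant $1$.

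**Step 5: the Dirichlet form.** By (5.4),
$$u_Q^2\le \frac{2}{m(Q)}\int_Qu^2dm+Cr(Q)^{\beta-\alpha}\Gamma(u)(Q).$$
Combine this with (5.3) and (W3), and sum over the $k$-cells. For every $k$,
$$\|u\|_{L^2(\mu)}^2\le Cb^{-2k}\mathcal E(u)+C_k\|u\|_{L^2(m)}^2.$$
So an $\mathcal E$-Cauchy sequence tending to $0$ in $L^2(m)$ also tends to $0$ in $L^2(\mu)$. Integration by parts in $x$ then shows that the limit of its gradients is $0$. Thus $(\mathcal E,\mathcal C)$ is closable on $L^2(m)$.

The functions $\varphi_Q$ separate points, so $\mathcal C$ is dense in $C(X)$. The form is Markovian and local on $\mathcal C$, and $\mathcal E(1)=0$. Its closure is therefore a strongly local regular Dirichlet form [FOT, §3.1]. By Steps 1, 3 and 4 and density, it satisfies (H) with $\Psi(r)=r^\beta$.

On $\mathcal C$ the energy measures are $\nabla u\cdot\nabla v\,\mu$. Their matrices have rank at most $n$, and the coordinates $x_1,\dots,x_n$ give the identity matrix. Hence $d_{\rm m}=n$. ∎

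### 5.2 Choice of weights

Three cases cover all triples in Theorem C with $n\ge2$.

**Case 1: $\beta>2$ and $2\le n<2\alpha/\beta$.** Here $\alpha>n$ and $\alpha-\beta>n-2$. We find $b$ and finitely many numbers $r_a\in[1/b,1)$, with $r_0=1/b$, such that
$$\sum_ar_a^\alpha=b^{-n},\qquad\sum_ar_a^{\alpha-\beta}=b^{2-n}.\tag{5.5}$$
Put $U=b^{-n}-b^{-\alpha}$ and $U'=b^{2-n}-b^{\beta-\alpha}$. Both are positive. As $b\to\infty$,
$$\bar r:=(U/U')^{1/\beta}\sim b^{-2/\beta},\qquad N:=U\bar r^{-\alpha}=U'\bar r^{\,\beta-\alpha}\sim b^{2\alpha/\beta-n}\to\infty.$$

The function $\chi(s)=s^\alpha-s^{\alpha-\beta}$ is nonpositive on $(0,1]$ and increases from $0$ to $\infty$ on $[1,\infty)$. For $s\in(0,1]$, let $s_*\ge1$ solve $\chi(s_*)=-\chi(s)$. Then $s_*$ is bounded and continuous in $s$. The function
$$g(s)=s^\alpha+s_*^\alpha=s^{\alpha-\beta}+s_*^{\alpha-\beta}$$
satisfies $g(0+)=1$ and $g(1)=2$. Fix $s_0$ with $g(s_0)=3/2$.

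Let $h=\lceil N/2\rceil$. For large $b$ we have $N/h\in[3/2,2]$, so some $s\in[s_0,1]$ has $g(s)=N/h$. In addition to $r_0=1/b$, take $h$ copies each of $\bar rs$ and $\bar rs_*$. These numbers satisfy (5.5). Since $\beta>2$, they lie in $[1/b,1)$ for large $b$.

Let every $S_k$ be the index set of the $r_a$, and set $\pi_k(a)=b^{n-2}r_a^{\alpha-\beta}$. Let $m$ be the product of Lebesgue measure and the Bernoulli measure with weights $b^nr_a^\alpha$. Both weight vectors sum to $1$ by (5.5).

Give a cell with address $a_1\cdots a_k$ the weight $r_{a_1}\cdots r_{a_k}$. Then (W1) holds, and (W3) holds with equalities. The addresses of intersecting $k$-cells differ in at most one digit, which gives (W2).

**Case 2: $n=2$ and $\alpha=\beta>2$.** Take $S_k=\{0\}$ and $b=4$, so $X$ is the square. Give the twelve boundary subsquares the ratio $1/4$, and the four inner ones the ratio $\bar r\in(1/4,1)$ defined by
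$$12\cdot4^{-\alpha}+4\bar r^\alpha=1.$$
Let $r(Q)$ be the product of the ratios, and let $m$ be the self-similar measure with $m(Q)=r(Q)^\alpha$. Then (W1) and (W3) hold.

Suppose two distinct $k$-cells meet. After the first level at which their ancestors differ, both pass only through boundary subsquares. Their weights therefore differ in at most one factor, which gives (W2). These are time changes of planar Brownian motion of the kind studied in [Ki].

**Case 3: $\beta=2$ and $n\le\alpha$.** This case is already covered by products, and we include it for completeness. Take $b=2$, $m=\mu$, and $r(Q)=2^{-k}$ for $k$-cells. Let $\pi_k$ be uniform on a set of size $2^{\lfloor k(\alpha-n)\rfloor-\lfloor(k-1)(\alpha-n)\rfloor}$. Then $\mu(Q)\asymp2^{-k\alpha}$, and (W1)–(W3) hold.

Proposition 5.1 now completes the proof of Theorem C. ∎
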